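\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{df}[teo]{Definition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}

\title[Orientable components of real 3-folds]{Orientable components of real 3-folds fibred by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which orientable 3-manifolds occur as a connected component of $W(\R)$, where $W$ is a real smooth projective 3-fold fibred by rational curves over a geometrically rational surface.

Catanese and Mangolte bounded the Seifert multiplicities and the orders of the lens space summands of such a component, assuming that all of $W(\R)$ is orientable. We remove this assumption. We also prove the converse: each manifold allowed by their bounds is the whole real locus of such a 3-fold.

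The main step is to follow one orientable component through the minimal model program, during which it may meet real singular points of higher index.
\end{abstract}

\maketitle
\tableofcontents

\section*{INTRODUCTION}

Every closed connected manifold is a component of the real locus of a smooth projective variety \cite{Na}, but varieties with many rational curves have few topological types. For geometrically rational surfaces, Comessatti \cite{Co} showed that an orientable component is a sphere or a torus. His theorem says nothing about, and needs nothing from, the other components.

The known analogue for a 3-fold $W\to X$ fibred by rational curves assumes that the whole of $W(\R)$ is orientable. Under this hypothesis Koll\'ar \cite{KoII,KoIII} proved that each component is, up to summands $\PP^3(\R)$ and $S^1\times S^2$, a Seifert manifold or a connected sum of lens spaces. Let $n_1,\dots,n_k$ be the multiplicities of the multiple fibres, or the orders of the lens spaces. For $X$ geometrically rational, Catanese and Mangolte \cite{CM1}, \cite[Theorem 0.1]{CM2} proved that
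\begin{equation}\label{eq:main}
\sum_{l=1}^k\Bigl(1-\frac1{n_l}\Bigr)\le 2,
\end{equation}
so that $k\le4$, and that $k=0$ when the base is a torus.

In the other direction, Huisman and Mangolte \cite{HM1,HM2} realized all orientable Seifert manifolds and all sums of lens spaces, with no condition on $X$. For $X$ geometrically rational, \cite{KoIII} realizes the spherical and the euclidean manifolds, and some Nil manifolds. A survey is given in \cite{Ma}.

Our main result removes the hypothesis on the other components and gives the exact list. As in \cite{KoIII}, Seifert fibrations are locally modelled on fibred solid tori, and their base may be nonorientable.

\begin{teo}\label{teo:main}
For a closed connected orientable 3-manifold $N$, the following are equivalent.
\begin{enumerate}
\item $N$ is diffeomorphic to a connected component of $W(\R)$, for some real smooth projective 3-fold $W\to X$ fibred by rational curves over a geometrically rational surface.
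\item $N$ is diffeomorphic to $W(\R)$ for some such $W$.
\item $N=N_0\,\#^a\PP^3(\R)\,\#^b(S^1\times S^2)$, where $a,b\ge0$ and $N_0$ is one of the following:
\begin{enumerate}
\item a Seifert manifold over $S^2$ or over a nonorientable surface, whose multiplicities satisfy \eqref{eq:main};
\item a circle bundle over $S^1\times S^1$;
\item a connected sum of two lens spaces;
\item a connected sum of three lens spaces of order $3$.
\end{enumerate}
\end{enumerate}
\end{teo}

Thus the Euler number, the remaining Seifert invariants, and the types and orientations of the lens spaces are subject to no restriction. For the Seifert geometries (see \cite{Sc}) we obtain the following.

\begin{cor}\label{cor:geom}
Every closed connected orientable 3-manifold with geometry $S^3$, $S^2\times\R$, $E^3$ or $\operatorname{Nil}$ is the real locus of a smooth projective rationally connected 3-fold fibred by rational curves.

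A closed connected orientable 3-manifold with geometry $\HH^2\times\R$ or $\widetilde{\operatorname{SL}_2\R}$ is a real component of such a 3-fold if and only if its base orbifold is nonorientable and satisfies \eqref{eq:main}.
\end{cor}

The global hypothesis enters \cite{CM2} through \cite{KoII}, where it ensures that the minimal model program creates no real point of index $>1$. Without it, an orientable component may run into such a point. For example, consider
$$\{x^2+y^2=f(z^2,u)\}/\tfrac12(1,1,1,0),$$
where $f$ is a general cubic form with three real factors. The blow-up with weights $\frac12(3,3,1,2)$ is smooth at its real points, and its exceptional divisor has real locus $S^2\sqcup\PP^2(\R)$. The contraction joins an orientable neighbourhood of $S^2$ to a nonorientable neighbourhood of $\PP^2(\R)$. We show that the conclusion of \cite[Theorem 1.2]{KoII} nevertheless holds for each orientable component.

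\begin{teo}\label{teo:mmp}
Let $W$ be a real smooth projective 3-fold, $N$ an orientable component of $W(\R)$, and $W\dashrightarrow V$ a sequence of steps of the minimal model program over $\R$. Then the topological normalization of the birational transform of $N$ in $V(\R)$ is a closed orientable 3-manifold. Moreover, $N$ is a connected sum of its components and of copies of $\PP^3(\R)$ and $S^1\times S^2$.
\end{teo}

We start from an observation of Koll\'ar \cite{KoII}: a divisor of discrepancy at most $1$ over a singular point of $V$ is already a divisor on $W$. Unlike \cite{KoII}, we do not classify the contractions. We first show that all the relevant links are spheres, using normal forms and weighted blow-ups of the kind studied in \cite{KoI,KoII,Mar}. We then control the singular curves of an exceptional divisor by a vanishing theorem and a parity argument, based on Mori's sheaf $\operatorname{gr}^0\omega$ \cite{Mo88}. To deduce Theorem~\ref{teo:main}, we use the classification of Mori and Prokhorov \cite{MP1,MP2} and the theorems on Du Val surfaces of \cite{KoIII,CM1,CM2}. We do not treat nonorientable components, and we do not claim that the 3-folds constructed here are rational over $\R$.

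Section~\ref{sec:adm} isolates the local property inherited from an orientable component. Sections~\ref{sec:links} and~\ref{sec:index} draw its consequences at singular points, and Section~\ref{sec:mmp} proves Theorem~\ref{teo:mmp}. Sections~\ref{sec:conic} and~\ref{sec:rc} prove the implication (1)$\Rightarrow$(3). Section~\ref{sec:orbi} proves (3)$\Rightarrow$(2), by an approximation argument in the spirit of \cite{HM1,HM2}.

\section{Orientable components and discrepancies}\label{sec:adm}

Varieties, analytic germs, maps and coordinates are real unless otherwise stated. Let $V$ be a 3-fold with terminal, hence isolated, singularities, and let $V^\circ$ be the manifold of its smooth real points.

A \emph{branch} at $P\in V(\R)$ is a connected component of a small punctured neighbourhood of $P$ in $V(\R)$. It is a punctured cone over a closed surface, its \emph{link}. An \emph{arc} is a nonconstant analytic germ $(\R,0)\to V(\R)$; it has two \emph{halves}.

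\begin{df}
An oriented union $\NN$ of connected components of $V^\circ$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(A1)] If one half of an arc lies in $\NN$, so does the other.
\item[(A2)] Let $Z\to V$ be the normalized blow-up of an ideal cosupported at a singular point, and $D$ an exceptional divisor of discrepancy $a(D,V)\le1$. Let $z\in D(\R)$ be a smooth point of $Z$ and of the exceptional locus. If the two sides of $D(\R)$ at $z$ map into $\NN$, then the orientation of $\NN$ extends to a neighbourhood of $z$ in $Z(\R)$.
\end{itemize}
We denote by $\widehat\NN$ the topological normalization of the closure of $\NN$. It is obtained by adding one point for each branch of $\NN$ at a singular point.
\end{df}

Orientations extend across subsets of codimension two. So it suffices to check (A2) at general points $z$, and the condition depends only on the valuation $D$. The blow-ups in (A2) are the same in the algebraic and in the analytic category.

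Let $W=V_0\dashrightarrow V_1\dashrightarrow\cdots$ be steps of the minimal model program over $\R$ (see \cite[\S3]{KoII}), and let $N$ be an oriented component of $W(\R)$. Choose a resolution $\widetilde V_i\to V_i$ which is an isomorphism over the smooth locus. The set of real components is a birational invariant of smooth projective varieties, so $N$ corresponds to a component $\widetilde N_i$ of $\widetilde V_i(\R)$. Put $\NN_i=\widetilde N_i\cap V_i^\circ$.

The closure of $\NN_i$ is the birational transform of $N$. It is connected, being the image of $\widetilde N_i$. Since $V_i\dashrightarrow W$ is an open immersion outside codimension two, $\NN_i$ inherits an orientation.

\begin{lem}\label{lem:adm}
The set $\NN_i$ is admissible. It contains only finitely many points at which $V_i\dashrightarrow V_{i-1}$ is not a local isomorphism.
\end{lem}

\begin{proof}
Arcs lift to $\widetilde V_i$, which gives (A1).

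Discrepancies do not decrease in a step of the program, and they increase when the centre lies in the modified locus \cite[Lemma 3.38]{KM}. A divisor $D$ as in (A2) therefore has $a(D,W)<1$. As $W$ is smooth, $D$ is a divisor on $W$, and (A2) follows from the orientability of $N$.

The same argument applies to the divisor obtained by blowing up a curve $C\subset V_i$ along which $V_i\dashrightarrow V_{i-1}$ is not an isomorphism. If $C(\R)\cap\NN_i$ contained an interval, the orientation would thus extend across the real exceptional surface. This is impossible, because the Jacobian of the blow-up changes sign there.
\end{proof}

\begin{lem}\label{lem:cover}
Let $V'\to V$ be a finite cover, \'etale outside finitely many points, with $V'$ normal. Then $V'$ is terminal, and the components of $V'^\circ$ lying over an admissible set form an admissible set.
\end{lem}

\begin{proof}
Condition (A1) is clear. Let $D'$ be an exceptional divisor over $V'$, $D$ the corresponding divisor over $V$, and $e$ the ramification index. Then $a(D',V')+1=e(a(D,V)+1)$, see \cite[Proposition 5.20]{KM}. Hence $V'$ is terminal, and $a(D',V')\le1$ forces $e=1$ and $a(D,V)\le1$. By purity, singular points of $V'$ lie over singular points of $V$. So (A2) for $D$ implies (A2) for $D'$.
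\end{proof}

Let $P\in V(\R)$ have index $r$, and let $\theta$ be a generator of $\OO(rK_V)$ at $P$. The index one cover $V^\sharp$ carries a generator $\Omega$ of its canonical sheaf with $\Omega^r=\theta$. If $r$ is odd, then $V^\sharp(\R)\to V(\R)$ is a homeomorphism, and $\theta$ orients every branch.

If $r$ is even, there are two real covers, defined by $\theta$ and $-\theta$. A branch lifts to exactly one of them, according to the sign of $\theta$ on it. Its preimage is its orientation cover, with involution $\iota=-1\in\mu_r$. In particular, \emph{an $\iota$-invariant branch of $V^\sharp$ does not lie over $\NN$}.

\section{Links of real terminal singularities}\label{sec:links}

\begin{prop}\label{prop:sphere}
If $\NN$ is admissible, the link of every branch of $\NN$ is a sphere. Hence $\widehat\NN$ is an oriented 3-manifold.
\end{prop}

An orientable branch is homeomorphic to a branch of an index one cover. By Lemma~\ref{lem:cover}, we may thus assume that $V=\{\Phi(x,y,z,t)=0\}$ is an isolated compound Du Val singularity. A subscript on a power series denotes its homogeneous part of that degree.

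Call two branches \emph{adjacent} if they contain the two sides of a divisor of discrepancy $1$ at a point as in (A2). A branch adjacent to a branch of $\NN$ lies in $\NN$, by (A1). The form $\Omega$ changes sign across such a divisor, so it induces the given orientation on exactly one of the two branches. Therefore \emph{no branch of $\NN$ belongs to a cycle of adjacencies of odd length}. In particular, none is adjacent to itself.

\begin{lem}\label{lem:weights}
Give the coordinates positive integral weights $w_i$. Let $\Phi_w$ be the leading form of $\Phi$, and suppose that its weight is $\sum w_i-2$. Let $p$ be a real zero of $\Phi_w$ with $d\Phi_w(p)\ne0$, having a nonzero coordinate of weight $1$. Then there is an arc with coordinates $s^{w_i}(p_i+O(s))$ whose halves lie in adjacent branches.
\end{lem}

\begin{proof}
In the chart of the weighted blow-up given by that coordinate, the strict transform of $V$ and its exceptional divisor $\{s=0\}$ are smooth at $p$. The form $\Omega$ vanishes there to order $\sum w_i-1-w(\Phi)=1$. Take a transversal arc.
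\end{proof}

\subsection{Quadratic part of rank at least two}\label{ss:cA}
The equation is $xy=f(z,t)$ or $x^2+y^2=f(z,t)$, with $f$ reduced of multiplicity $n\ge2$. Say that $f$ is \emph{definite} if the origin is its only real zero.

Consider $xy=f$. If $f$ is definite, there are two branches, distinguished by the sign of $x$, and both links are spheres. Otherwise there is a single branch. It is adjacent to itself, by the weights $(1,n-1,1,1)$.

Consider $x^2+y^2=f$. The links are spheres, one for each sector where $f\ge0$, unless $f$ is positive definite. In that case there is a single branch. It is adjacent to itself, by the weights $(\frac n2,\frac n2,1,1)$.

\medskip
In the remaining cases $\Phi=x^2+g(y,z,t)$, with $g$ of multiplicity $3$. Branches correspond to \emph{regions}, that is, to components of the punctured germ $\{g\le0\}$. We identify a region with the planar surface that it cuts on a small sphere. The link is the double of this surface, so we must show that the regions of $\NN$ are discs.

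By Weierstrass preparation we can arrange that
\begin{equation}\label{eq:trig}
g=y^3+a(z,t)y+b(z,t).
\end{equation}
Let $R_0$ be the region containing the points below the smallest real root in $y$. Any other region lies between the two larger roots. It is therefore a disc, unless it projects onto the whole circle of directions of the $(z,t)$-plane. In that case $4a^3+27b^2\le0$ everywhere.

\subsection{The cubic $g_3$ is reduced}

\begin{lem}\label{lem:thin}
If $g_3$ is reduced, no region of $\NN$ meets a real plane through the origin which is transversal to the cubic. All half-arcs in such a region have the same tangent ray, and this ray lies over a singular point of the cubic.
\end{lem}

\begin{proof}
Let $p$ be a smooth real point of the cone $g_3=0$. By the weights $(2,1,1,1)$, the regions bordering the rays $p$ and $-p$ are adjacent. A transversal plane meets $\{g\le0\}$ in one or three sectors. The antipodal pairing of their boundary rays arranges these sectors in a cycle of length one or three. This proves the first assertion.

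Two distinct rays are separated by a general plane, so the tangent ray is unique. If it did not lie over a singular point of the cubic, the region would contain an open cone.
\end{proof}

In general coordinates the plane $t=0$ is transversal. It meets $R_0$ and every region that projects onto the circle. So the regions of $\NN$ are discs.

\subsection{The cubic is a triple line}
In \eqref{eq:trig} we have $\operatorname{ord}a\ge3$ and $\operatorname{ord}b\ge4$. Since the singularity is compound Du Val, $a_3,b_4,b_5$ do not all vanish. The inequality $4a^3+27b^2\le0$ would force $\operatorname{ord}a\ge4$ and $\operatorname{ord}b\ge6$. So only $R_0$ needs attention. We show that it is a disc or is adjacent to itself.

\smallskip
(i) \emph{$b_4$ takes a negative value}, say at $(z,t)$. Use the weights $(2,2,1,1)$, for which $\Phi_w=x^2+b_4$. Near the directions $\pm(z,t)$ there is only one real root. Hence both halves of the arc lie over $R_0$.

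\smallskip
(ii) \emph{$b_4\ge0$, and $a_3,b_4,b_5$ have a common real zero}, say $z=0$. Then $z^2$ divides $b_4$. For the weights $(3,2,2,1)$, the form $\Phi_w=x^2+y^3+\cdots$ has weight $6$. Take $p=(x,y,0,1)$ with $y\ll0$. Both halves of the arc lie below the smallest root.

\smallskip
(iii) \emph{$b_4=0$, and we are not in case} (ii). Since $b_5$ has a real zero, $a_3\ne0$. Choose a ray across which $a_3$ changes sign. Passing to the opposite ray if necessary, we have $b_5<0$ on it.

Near this ray, the plane $y=0$ lies in $\{g<0\}$. It lies in $R_0$, because there is only one real root where $a_3>0$. Over a nearby direction with $a_3<0$, the value $y=0$ lies between the two larger roots. Over the opposite direction there is only one real root. So all points of $\{g\le0\}$ near these two directions belong to $R_0$. We conclude with the weights $(3,2,1,1)$, for which $\Phi_w=ya_3+b_5$.

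\smallskip
The remaining case is settled by the next lemma.

\begin{lem}
Suppose that $b_4\ge0$, that $b_4\ne0$, and that $R_0$ is not a disc. Then $a_3,b_4,b_5$ have a common real zero.
\end{lem}

\begin{proof}
The set $\{g>0\}$ is disconnected, so it has a component $H$ lying between the two smaller roots. Put $\rho=|(z,t)|$. On $H$ we have $y=O(\rho^{3/2})$ and $b=O(\rho^{9/2})$. Hence $H$ is tangent to a ray on which $b_4$ vanishes, say $y=z=0$, $t>0$.

The function $g$ has a maximum on each slice $t=\mathrm{const}$ of $H$. By curve selection, there is a Puiseux arc $(y(t),z(t),t)$ in $H$ along which $g_y=g_z=0$ and $g_{zz}\le0$. Let $M(t)>0$ be the value of $g$ on it, and put $\kappa^2=|y(t)|t+t^3$.

On the segment $y=y(t)$, $|z|\le t$, we have $g_{zz}=(b_4)_{zz}+O(\kappa^2)$. Since $\kappa=o(t)$ and $b_4\ge0$, the inequality $g_{zz}\le0$ gives $b_4=cz^4$ with $c>0$, and then $z(t)=O(\kappa)$. Integrating twice from $z(t)$, we get $g\ge M-O(\kappa^4)$ on the segment. The segment leaves $H$, so $M=O(\kappa^4)$. Along the arc we then also have $tg_t=tM'=O(\kappa^4)$.

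The terms $z^4$, $yt^4$ and $t^6$ are $O(\kappa^4)$ along the arc. Evaluating $g$, $yg_y$ and $zg_z+tg_t$, we find that
$$y^3+ya_3+b_5,\qquad 3y^3+ya_3,\qquad 3ya_3+5b_5$$
are all $O(\kappa^4)$. This linear system has determinant $-1$. So $y^3$ and $b_5$ are $O(\kappa^4)=O(y^2t^2+t^6)$. It follows that $y=O(t^2)$, then that $b_5=O(t^6)$ and $a=-3y^2=O(t^4)$. Thus $a_3$ and $b_5$ vanish at $z=0$.
\end{proof}

\subsection{The cubic contains a double line}
Here $g_3=y^2z$, and we use the normal form (see \cite{KoI})
$$g=y^2z+2yc(t)+h(z,t),\qquad \operatorname{ord}c\ge3,\quad\operatorname{ord}h\ge4.$$
We draw the regions on the boundary of the cylinder $|y|\le\varepsilon$, $|(z,t)|\le\varepsilon$. Each cap $y=\pm\varepsilon$ meets $\{g\le0\}$ in a half-disc, which belongs to a region $R_\pm$. By the weights $(2,1,1,1)$, the regions $R_+$ and $R_-$ are adjacent.

For $z\le0$ the function $g$ is concave in $y$, so every point of $\{g\le0\}$ is joined vertically to a cap. For $z\ge0$ it is convex in $y$. Hence every region other than $R_\pm$ is a disc. If $R_+=R_-$, this region is adjacent to itself and we are done.

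Assume that $R_+\ne R_-$. Each of them then meets every vertical segment in a connected set. If one of them is not a disc, it meets all vertical segments. In that case the discriminant $\Delta=c^2-zh$ is nonnegative for $z>0$. It is also nonnegative for $z<0$, since the caps are not joined.

Let $2m$ be the multiplicity of $\Delta$. From $\Delta(0,t)=c^2$ we get $\operatorname{ord}c\ge m$, and then $\operatorname{ord}h\ge2m-1$. For the weights $(m,m-1,1,1)$ we have $\Phi_w=y^2z+2yc_m+h_{2m-1}$. Over a general direction with $z<0$, this form has two simple real roots, bordering $R_+$ and $R_-$. Over the opposite direction, both roots border the same region $R$. So $R_+,R_-,R$ form a cycle of length three, and $R_\pm$ do not belong to $\NN$.

This completes the proof of Proposition~\ref{prop:sphere}. \qed

\section{Points of higher index}\label{sec:index}

Let $\NN$ be admissible, and let $P$ be a real point of index $r>1$. The local ring of a real cover $V^\sharp$ is graded by $\Z/r$; we normalize the grading so that $\Omega$ has degree $1$. We choose a homogeneous equation $\Phi$ in homogeneous coordinates. For $r$ even, the other cover is obtained by multiplying each coordinate of degree $d$ by $\exp(\pi d\sqrt{-1}/r)$.

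Mori's classification (\cite{Mo85}, \cite[\S6]{Re}; see \cite{KoI} for the real forms) and the equivariant Morse lemma give the following possibilities. The degrees are those of $(x,y,z,u)$.
\begin{itemize}
\item \emph{Split type}: $xy=f(z^r,u)$, degrees $(b,-b,1,0)$, with $0<b<r$ and $b$ prime to $r$. Taking $f=u$ gives all cyclic quotient points.
\item $cAx/4$: $\Phi=y^2+q(x,z)+(\text{order}\ge3)$ with $q\neq0$ quadratic, degrees $(1,3,1,2)$.
\item $cD/3$: $\Phi=u^2+g(x,y,z)$, where $g$ has leading form $x^3+c(y,z)$ with $c\ne0$, degrees $(2,1,1,0)$.
\item $r=2$: degrees $(1,1,1,0)$, and $\Phi$ is invariant and singular, with nonzero quadratic part $q(x,y,z)$ in the odd variables.
\end{itemize}
The $u$-axis is never contained in $V^\sharp$, since $\mu_r$ acts freely outside the origin.

\subsection{Exclusion of branches}

\begin{lem}\label{lem:excl}
\begin{enumerate}
\item[(a)] $\NN$ has no branch at a point of split type.
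\item[(b)] If $r=2$, no branch of $\NN$ lifts to a cover with equation $x^2-u^2+f(y,z)=0$.
\item[(c)] At a point of type $cAx/4$, both covers have an $\iota$-invariant branch. All branches of $\NN$ lift to the same cover, and $q\ge0$ on this cover.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $v=z^r$ and $\xi=xz^{-b}$, and let $k$ be the multiplicity of $f(v,u)$. For $0\le j<k$, the formulae
$$(\xi,v,u)=(s^j\xi',\,s,\,su'),\qquad\xi'\ne0,$$
define a chart of the blow-up of $V$ with weights $\frac1r(b+jr,\,kr-b-jr,\,1,\,r)$. We may take $\theta=v\,(d\xi\wedge dv\wedge du/\xi v)^r$. This vanishes to order one on $D_j=\{s=0\}$, so $a(D_j,V)=1/r$. We use the description of the branches of $xy=f$ given in \ref{ss:cA}.

Let $r$ be odd. Then $\theta$ changes sign across $D_j$, so the two sides of $D_j$ cannot lie in the same branch of $\NN$. If there is a single branch, use $D_0$. Otherwise $f$ is definite, $k\ge2$, and the branches are distinguished by the sign of $x$. For one of the values $j=0,1$, the function $x$ keeps its sign across $D_j$. This excludes both branches.

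Let $r$ be even. Then $b$ is odd, and $V$ has exactly two branches, one for each sign of $v$. They contain the two sides of $D_0$, so if one lies in $\NN$, both do. Then neither cover has an invariant branch, so $f(v,u)$ is definite and $k\ge2$. On each of the two branches the orientation is given by $\pm x\Omega$, hence by $\pm\,d\xi\wedge dv\wedge du$. This form vanishes to order $j+1$ on $D_j$. So the orientation cannot extend across both $D_0$ and $D_1$.

\smallskip
(b) By \ref{ss:cA}, all branches are invariant unless $f$ is negative definite. In that case they are distinguished by the sign of $x$. Let $2k$ be the multiplicity of $f$. If $k$ is even, each branch is adjacent to itself, by the weights $(k,1,1,k)$.

If $k$ is odd, put $(x,y,z,u)=(s^kx',sy',sz',s^{k+1})$ and $w=s^2$. The equation becomes
$$x'^2-w+f_{2k}(y',z')+wf_{2k+2}(y',z')+\dots=0.$$
It determines $w$ as an even function of $(x',y',z')$. We obtain a map $(\R^3,0)\to V(\R)$ which is invariant under $-1$. Outside the origin, it is an \'etale chart of the blow-up with weights $\frac12(k,1,1,k+1)$. The exceptional divisor $\{w=0\}$ is reduced and has discrepancy $\frac12$.

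The set $\{w>0\}$ maps to the branch in question. If this branch lay in $\NN$, conditions (A1) and (A2) would give an orientation of $(\R^3,0)$ invariant under $-1$. This is absurd.

\smallskip
(c) We can write $\Phi=y^2\pm x^2+f(z,u)$, with the minus sign whenever $q$ takes a negative value. The function $f(0,u)$ is odd and nonzero. With the minus sign, there is thus a single branch, which is invariant. With the plus sign, the circles $z=0$, $x^2+y^2=-f(0,u)$ lie in an invariant branch. Finally, passing to the other cover replaces $q$ by $-q$.
\end{proof}

\subsection{Exclusion of cycles}
For a reduced curve $C\subset V$, put $L_C=(\omega_V\otimes\OO_C)/\mathrm{torsion}$. This is the sheaf $\operatorname{gr}^0_C\omega$ of \cite{Mo88}.

Let $C$ be smooth, and let $P\in C$ have index $r$. A local generator of $L_C$ is given by a section $\phi\Omega$ of $\omega_V$, where $\phi$ has degree $-1$. Let $j=j_P(C)$ be the order on $C$ of the function $\phi^r=(\phi\Omega)^r/\theta$. It is positive exactly when $r>1$. If $C$ is compact, then
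\begin{equation}\label{eq:deg}
K_V\cdot C=\deg L_C+\sum_{P\in C(\C)} j_P(C)/r_P .
\end{equation}
Let $\ell_C$ be the linear form, defined up to a scalar, which evaluates sections of $\omega_V$ in the fibre of $L_C$ at $P$.

\begin{lem}\label{lem:curve}
Let $C$ be a smooth real curve through a real point $P$ of index $r>1$. Suppose that $j<r$, and that a half of $C(\R)$ lies in a branch $B$ of $\NN$ at $P$. Then $(r,j)=(2,1)$ or $(3,2)$, and $\ell_C$ depends only on $B$.
\end{lem}

\begin{proof}
Both halves lie in $\NN$, by (A1), and $P$ is not of split type. Let $s$ be a parameter on $C$. On a lifted half, a function of degree $d$ is a Puiseux series in $s$ with exponents in $-dj/r+\Z$.

\smallskip
\emph{Type $cAx/4$.} If $j$ is odd, the halves lift to different covers, contradicting Lemma~\ref{lem:excl}(c). If $j=2$, all coordinates have order at least $\frac12$. Since $\phi$ has order $\frac12$, so does $y$. As $q\ge0$, the term $y^2+q$ has order $1$. All other terms of $\Phi$ have larger order, a contradiction.

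\smallskip
\emph{Type $cD/3$.} If $j=1$, then $x$ has order $\frac13$, while $y,z$ have order at least $\frac23$ and $u$ has order at least $1$. So $x^3$ is the only term of $\Phi$ of order $\le 1$, which is impossible. Hence $j=2$.

The cubic $x^3+c(y,z)$ is reduced and has at most one singular point. By Lemma~\ref{lem:thin}, the projected arc is tangent to the corresponding line. We take this line as the $z$-axis, so that $y^2$ divides $c$. Since $\phi$ has order $\frac23$, the coordinate $z$ has order $\frac13$. The lift of $C$ is thus
$$z=\tau,\qquad x=\lambda\tau^2+O(\tau^5),\qquad y=O(\tau^4),\qquad u=O(\tau^3).$$
There is a monic cubic polynomial $p$ such that, for bounded $\lambda'$ and $|y|\le|\tau|$,
$$g(\lambda'\tau^2,y,\tau)=c(y,\tau)+p(\lambda')\tau^6+O(|y\tau^5|+|\tau|^9).$$
In particular $p(\lambda)\le0$.

Suppose that $\lambda$ is not a multiple root of $p$. Then there is $\lambda'$ close to $\lambda$ with $p(\lambda')<0$, and the halves of the arc $(\lambda'\tau^2,0,\tau)$ lie in the same regions as those of $C$. Choose a small $\eta>0$, and the sign of $\tau$, so that $c(y,\tau)<0$ for $0<y/\tau\le\eta$. As $y$ moves from $0$ to $\eta\tau$, the function $g$ stays negative. We obtain a second tangent ray in a region of $\NN$, contradicting Lemma~\ref{lem:thin}. So $\lambda$ is the unique multiple root of $p$, and this determines $\ell_C$.

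\smallskip
\emph{Index two.} Here $j=1$, and the halves lift to different covers. A lifted half has the form $(x,y,z)=p\tau+O(\tau^3)$, $u=O(\tau^2)$, with $p\ne0$ and $q(p)=0$. We must show that $B$ determines the line $\R p$.

If $q$ is indefinite, $P$ is of split type. If $q$ is semidefinite of rank $\ge2$, it has at most one real isotropic line. So we may assume that $\Phi=x^2+g(y,z,u)$, where $g$ has no quadratic terms in $y,z$. If $g$ contains $u^2$, one of the two covers is as in Lemma~\ref{lem:excl}(b), a contradiction. Hence $g$ has multiplicity $3$. If $g_3$ is reduced, we apply Lemma~\ref{lem:thin}. Otherwise, by invariance, we may assume that $g_3=u^3$ or $g_3=y^2u$.

If $g_3=u^3$, write $g=u^3+au+b$, with $a,b$ even in $(y,z)$. Then $a_3=b_5=0$, so $b_4\ne0$. The region $R_0$ is invariant. Every other region is tangent to a single ray, on which $b_4$ vanishes.

If $g_3=y^2u$, we claim that $p$ lies on the $z$-axis. Otherwise each half of $C$, on its own cover, lies in a region which contains the rays of one of the cones $\{u<0,\ \pm y>0\}$. Now
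$$g(y,0,u)=h(u)+y^2\bigl(u+O(u^2+y^2)\bigr),\qquad h\ne0,$$
and passing to the other cover replaces $h$ by $-h$. On the cover where $h<0$ for $u<0$, the two cones are joined within $\{g<0\}$. Their region is then invariant, a contradiction.
\end{proof}

\begin{prop}\label{prop:forest}
Let $\Gamma\subset V$ be a compact reduced real curve, with $K_V$ negative on each of its components. Suppose that $H^1(\OO_\Gamma)=H^1(L_\Gamma)=0$. Then the preimage of $\Gamma(\R)$ in $\widehat\NN$ is a graph without cycles.
\end{prop}

\begin{proof}
The components $C_i$ of $\Gamma_\C$ are smooth rational curves, and $\deg L_{C_i}<0$ by \eqref{eq:deg}. The inclusion $L_\Gamma\subset\bigoplus L_{C_i}$ has a cokernel of finite length. Since $H^0(L_{C_i})=0$ and $H^1(L_\Gamma)=0$, we get
$$L_\Gamma=\bigoplus L_{C_i},\qquad \deg L_{C_i}=-1.$$
By \eqref{eq:deg}, $j_P(C_i)<r_P$ at every point. Moreover, the forms $\ell_{C_i}$ of two components through the same point are linearly independent.

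Suppose that there is a cycle. It cannot pass from one component to another. Indeed, at a point of index one the sheaf $\omega_V$ is invertible, and at the other points Lemma~\ref{lem:curve} applies. So the cycle maps homeomorphically onto $C(\R)$, for one real component $C$.

The orientation of $\NN$ orients the real line bundle $L_C$ away from the singular points of $V$. At a singular point, both halves of $C(\R)$ lie in the same branch, so $(r,j)\ne(2,1)$. Thus $r$ is odd and $j$ is even. The branch is oriented by $\pm\theta$, and $(\phi\Omega)^r/\theta$ does not change sign along $C(\R)$. Hence the orientation of $L_C$ extends across the point. But a line bundle of odd degree is not orientable over $C(\R)$.
\end{proof}

\section{The steps of the minimal model program}\label{sec:mmp}

\begin{lem}\label{lem:vanish}
Let $g\colon V\to Y$ be a step of the program which contracts a divisor $E$ to a finite set. Let $\Gamma$ be the union of the curves along which $E$ is singular. Then $H^1(\OO_\Gamma)=H^1(L_\Gamma)=0$.
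\end{lem}

\begin{proof}
We work over $\C$. Choose an effective Cartier divisor $H$ which contains $\Gamma$ and no component of $E$. Put $\Delta=(1-\varepsilon)E+2\varepsilon H$. For small rational $\varepsilon>0$, we have $\lfloor\Delta\rfloor=0$, the divisor $-\Delta$ is $g$-ample, and $\Delta$ has multiplicity $\ge2$ along $\Gamma$.

Let $D=0$ or $D=K_V$. Let $\pi\colon Z\to V$ be a log resolution, and put
$$\mathcal J=\pi_*\OO_Z\bigl(K_Z+\lceil\pi^*(D-K_V-\Delta)\rceil\bigr)\subset\OO_V(D).$$
The divisor $D-K_V-\Delta$ is $g$-ample. Kawamata--Viehweg vanishing for $\pi$ and for $g\pi$ gives $R^2g_*\mathcal J=0$. We also have $R^1g_*\OO_V(D)=0$, by Kawamata--Viehweg vanishing if $D=0$ and by Grauert--Riemenschneider vanishing if $D=K_V$. Hence $R^1g_*(\OO_V(D)/\mathcal J)=0$.

On the smooth locus of $V$, the sheaf $\mathcal J$ is $\OO_V(D)$ times the multiplier ideal of $\Delta$. So $\OO_V(D)/\mathcal J$ has support of dimension $\le1$, containing $\Gamma$. It surjects onto $\OO_\Gamma$, respectively onto $L_\Gamma$, and the lemma follows.
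\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:mmp}]
Each $\widehat\NN_i$ is a closed oriented 3-manifold, by Lemma~\ref{lem:adm} and Proposition~\ref{prop:sphere}. Consider a step $V_i\dashrightarrow V_{i+1}$, and let $K\subset\widehat\NN_i$ be the preimage of its exceptional locus.

By Lemma~\ref{lem:adm}, the step identifies $\widehat\NN_i\setminus K$ with the complement of a finite set in $\widehat\NN_{i+1}$. So a regular neighbourhood $U$ of $K$ is bounded by spheres, and $\widehat\NN_{i+1}$ is obtained by removing $U$ and capping with balls. It suffices to show that each component of $U$ is a connected sum of $S^3$ and copies of $\PP^3(\R)$ and $S^1\times S^2$, with some balls removed.

For a flip, or for a contraction of a divisor to a curve, $K$ is a graph. Each component of $U$ is then a handlebody bounded by a sphere, that is, a ball.

Suppose that a divisor $E$ is contracted to a finite set. By Lemma~\ref{lem:vanish} and Proposition~\ref{prop:forest}, $K$ is a smooth surface outside a graph without cycles, possibly with isolated vertices. A regular neighbourhood of this graph is a union of balls, whose boundaries meet $K$ in disjoint circles. Replace the part of $K$ inside these balls by disjoint discs spanning the circles. We get a closed surface $\Sigma\subset U$.

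The manifold $U$ is obtained from a tubular neighbourhood of $\Sigma$ by adding balls and 1-handles. Since $\partial U$ consists of spheres, so does the boundary of the tubular neighbourhood. Hence each component of the latter is $S^2\times[0,1]$ or a punctured $\PP^3(\R)$. This gives the required description of $U$.
\end{proof}

\section{Real conic bundles}\label{sec:conic}

Let $W\to X$ be a smooth projective 3-fold fibred by rational curves, and let $N$ be an oriented component of $W(\R)$. The program over $X$ ends with an extremal contraction $f\colon V\to S$, where $S$ is birational to $X$ and $-K_V$ is $f$-ample. All fibres are curves, because $V$ is $\Q$-factorial over $\R$ and the relative Picard number is one. Let $\NN\subset V^\circ$ be the admissible set defined by $N$.

We call the branches of $S(\R)$ at a point its \emph{sheets}. The topological normalization of $S(\R)$ is denoted by $\overline{S(\R)}$.

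\subsection{The topological fibration}
We follow \cite[\S2]{KoIII}. Outside a finite set $T\subset S$, the map $f$ is a conic bundle \cite{Cu} with smooth total space and smooth discriminant curve, and its singular fibres are pairs of lines. A real line in such a pair has canonical degree $-1$, so its real circle does not lie in $\NN$.

Hence $f(\NN)\setminus T$ is a surface with boundary. The real fibres are circles over its interior and points over its boundary. Near a point of $T$, this surface consists of sectors and of whole sheets. We say that the latter are \emph{covered}. Adding one point for each sector and for each covered sheet, we obtain a compact surface $F$.

The preimage of $T$ in $\widehat\NN$ is a graph. Its regular neighbourhood is a union of handlebodies, bounded by one sphere for each sector and one torus for each covered sheet. So each sector gives a ball, and each covered sheet gives a solid torus. The \emph{multiplicity} of a covered sheet is the absolute value of the class of a nearby fibre in the fundamental group of its solid torus.

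We shall see that all multiplicities are positive. Then \cite[3.5, 3.7]{KoIII} gives the following description.
\begin{itemize}
\item Over a closed component of $F$, the manifold $\widehat\NN$ is Seifert fibred with these multiplicities.
\item Over a component with boundary, it is a connected sum of copies of $S^1\times S^2$ and of lens spaces whose orders are these multiplicities.
\end{itemize}

\begin{lem}\label{lem:smooth}
Let $s$ be a smooth point of $S$ whose sheet is covered. Then the scheme fibre over $s$ is reduced, and the multiplicity is $1$.
\end{lem}

\begin{proof}
The solid torus retracts onto a graph with exactly one cycle. Let $\Gamma$ be the reduced fibre. We have $H^1(\OO_\Gamma)=0$, because $R^1f_*\OO_V=0$. So $H^1(L_\Gamma)\ne0$, by Proposition~\ref{prop:forest}. Over a smooth base point, this implies that $\Gamma$ is the scheme fibre \cite[Theorem 4.4]{MP1}.

Hence $f$ is smooth at a general point of the cycle. A local section through this point is a properly embedded disc in the solid torus, which meets each nearby fibre transversally in one point.
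\end{proof}

The proof applies to any admissible set in a germ of such a fibration. By Lemma~\ref{lem:cover}, we may thus use it after the base change below.

\subsection{Singular points of the base}
By \cite[Theorems 1.2 and 1.2.7]{MP1} and \cite[Theorem 1.3]{MP2}, every singular point $s$ of $S$ is Du Val of type $A_{m-1}$. Write $(S,s)=S'/\mu_m$ with $S'$ smooth, and let $V'\to S'$ be the normalized base change. The same theorems show that, over $\C$, one of the following holds.
\begin{enumerate}
\item[(I)] $V'=\PP^1\times S'$, and $\mu_m$ acts faithfully on $\PP^1$. The two fixed points give cyclic quotient singularities of $V$.
\item[(II)] $V'$ is a conic bundle whose central fibre is a double line. The singular points of $V$ are cyclic quotients.
\item[(III)] $m=2$, and $V'$ is a conic bundle $x^2+u^2+\psi(y,z)t^2=0$, where $y,z$ are coordinates on $S'$ and $\psi(0)=0$. The involution changes the signs of $x,y,z$.
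\item[(IV)] The fibre contains exactly one point of index $>1$. It lies on every component of the fibre, and it is a cyclic quotient or of type $cAx/4$.
\end{enumerate}
Each sheet at $s$ is the image of the real plane of a real structure on $S'$.

\begin{lem}\label{lem:lift}
The restriction of $f$ to the closure of $\NN$ lifts continuously to $\overline{S(\R)}$. Hence $F$ maps into a single component $M$ of $\overline{S(\R)}$.
\end{lem}

\begin{proof}
Let $P$ be a point of the closure over a singular point $s$. By Lemma~\ref{lem:excl}, all branches of $\NN$ at $P$ lift to the same real index one cover $V^\sharp$. Here we use that, in case (III), the two covers have equations $x^2\pm u^2+\cdots$ with opposite signs.

The link of an isolated three-dimensional complex hypersurface singularity is simply connected. So $V^\sharp\to S$ lifts to $S'$, and the lift is real for a suitable real structure on $S'$. Therefore $V^\sharp(\R)$ maps into the closure of one sheet. This proves the first assertion. The second follows because the closure of $\NN$ is connected.
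\end{proof}

Recall that $A^+_{m-1}$ denotes the real singularity $x^2+y^2=z^m$.

\begin{lem}\label{lem:sing}
Suppose that a sheet at a singular point $s$ is covered. Then $s$ is of type $A^+_{m-1}$, and the multiplicity is $m$. If $m$ is even, $V$ has no real points over the other sheet.
\end{lem}

\begin{proof}
Give $S'$ and $V'$ the real structure $\sigma$ which corresponds to the covered sheet. Then the sheet of $S'$ is covered. So the central fibre of $V'$ is reduced, and it contains a cycle of real points. This excludes case (II). In case (III) it forces the two lines to be real, contradicting Lemma~\ref{lem:excl}(b).

In case (IV), the point $P$ of index $>1$ is real. The cycle in the solid torus runs along a real component of the fibre, so $P$ lies in the closure of $\NN$, by (A1). Thus $P$ is of type $cAx/4$. By Lemma~\ref{lem:lift} and its proof, all branches of one of its real covers lie over the covered sheet. Real conics are connected, so all these branches lie over $\NN$. This contradicts Lemma~\ref{lem:excl}(c).

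We are therefore in case (I). The two fixed points are not real, by Lemma~\ref{lem:excl}(a). Hence $\sigma$ acts on the central fibre by $w\mapsto1/\bar w$, and it commutes with $\mu_m$. So $\mu_m$ acts by rotations on $S'(\R)$, and freely on the circle $|w|=1$. This gives the type of $s$ and the multiplicity. For $m$ even, the other sheet corresponds to the real structure $w\mapsto-1/\bar w$, which has no real points.
\end{proof}

\section{Rationally connected 3-folds}\label{sec:rc}

\begin{proof}[Proof of Theorem~\ref{teo:main}, (1)$\Rightarrow$(3)]
We keep the notation of Section~\ref{sec:conic}. The Du Val surface $S$ is now geometrically rational. We use \cite[Theorem 0.2]{CM2}, which states the following. If a component of $\overline{S(\R)}$ contains points of types $A^+_{n_l-1}$, and contains only one of the two sheets whenever $n_l$ is even, then \eqref{eq:main} holds. By Theorem~\ref{teo:mmp}, it suffices to describe $\widehat\NN$.

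\smallskip
\emph{Suppose that $F$ has a closed component.} This component is open and closed in $M$. So $F=M$, and $\widehat\NN$ is connected and Seifert fibred over $M$. By Lemmas~\ref{lem:smooth} and~\ref{lem:sing} and the quoted theorem, its multiplicities satisfy \eqref{eq:main}.

If $M$ is orientable, we apply the classical Hodge index argument. The surface $M$ is a totally real suborbifold of $S(\C)$. Its normal bundle is its tangent bundle with the opposite orientation, so
$$[M]^2=-\chi(M)+\sum\Bigl(1-\frac1{n_l}\Bigr).$$
Conjugation fixes $[M]$ and changes the sign of the class of a real ample divisor, so these classes are orthogonal. The intersection form on $H_2(S(\C),\Q)$ has exactly one positive square. Hence $[M]^2\le0$, and $M$ is a sphere or a torus without multiple fibres. We are in case (a) or (b).

\smallskip
\emph{Suppose that every component of $F$ has a boundary.} Then $N$ is a connected sum of copies of $\PP^3(\R)$ and $S^1\times S^2$, and of $k$ lens spaces of orders $n_l\ge3$. By Lemma~\ref{lem:sing}, these correspond to distinct points of types $A^+_{n_l-1}$ on $M$. If $k\le2$ we are done, so assume that $k\ge3$.

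Run the minimal model program for $S$ over $\R$. Its birational steps contract curves to smooth points, and the real singular points on these curves have the form $x^2-y^2=z^m$ \cite[Theorem 9.6]{KoIII}. So our $k$ points survive, and they stay on one component of the normalization.

The result is a conic bundle or a Del Pezzo surface. On a conic bundle, a component contains at most two points of type $A^+_\mu$ with $\mu\ge2$ \cite[Proposition 2.4]{CM1}. On a Du Val Del Pezzo surface, the root system of the singular points embeds in $E_8$, and the roots of $E_8$ orthogonal to a subsystem $2A_2$ form a system $2A_2$. Hence all $n_l$ equal $3$. The quoted theorem now applies and gives $k=3$, which is case (d).
\end{proof}

\section{Two-dimensional orbifolds and the converse}\label{sec:orbi}

A point of type $A^+_{n-1}$ is the quotient of the plane by a rotation of order $n$. A reflexive sheaf near such a point corresponds to an equivariant vector bundle on the plane. We call the representation of $\Z/n$ on the central fibre its \emph{isotropy}.

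\subsection{The base surfaces}

\begin{lem}\label{lem:base}
Let $n_1,\dots,n_k\ge2$ satisfy \eqref{eq:main}, and let $\beta_l$ be prime to $n_l$. Then there exist:
\begin{itemize}
\item a geometrically rational projective surface $S$, whose singular points $s_1,\dots,s_k$ are real and of types $A^+_{n_l-1}$;
\item a component $M\cong S^2$ of $\overline{S(\R)}$ containing exactly one sheet at each $s_l$;
\item a reflexive sheaf $\EE_0$ of rank $2$, orientable along $M$, whose isotropy at $s_l$ is the rotation by $2\pi\beta_l/n_l$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to give affine models, since we can compactify and resolve all other singular points. In each case $\EE_0$ is the direct image of a reflexive sheaf $\mathcal L$ of rank one on $S_\C$. Rotations by opposite angles are isomorphic real representations, so only $\pm\beta_l$ matters.

If $k\le2$, complete the list with $1$'s and take
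$$u^2+v^2=z^{n_1}(1-z)^{n_2},\qquad M=\{0\le z\le1\}.$$
Put $\mathcal L=\OO(\beta_1D_1+\beta_2D_2)$, where $D_1$ and $D_2$ are the lines $u+\sqrt{-1}\,v=0$ in the planes $z=0$ and $z=1$.

If $k\ge3$, the list is one of
$$(2,2,n),\ (2,3,3),\ (2,3,4),\ (2,3,5);\qquad (2,2,2,2),\ (3,3,3),\ (2,4,4),\ (2,3,6).$$
Take $S=Y/G$ and $M=Y(\R)/G$. In the first four cases, $Y$ is the quadric $x^2+y^2+z^2=1$ and $G$ is a finite subgroup of $\operatorname{SO}(3)$. In the last four, $Y$ is the algebraic group $\operatorname{SO}_2\times\operatorname{SO}_2$ and $G\subset\operatorname{SL}_2(\Z)$ is cyclic of order $2,3,4,6$.

In both situations, rotation by a right angle is a $G$-invariant algebraic endomorphism of the tangent bundle, for an invariant metric. Let $L$ be one of its eigenbundles on $Y_\C$. At most one $n_l$ lies outside $\{2,3,4,6\}$, so there is an integer $\beta$ with $\beta\equiv\pm\beta_l\pmod{n_l}$ for all $l$. Let $\mathcal L$ be the sheaf of invariant sections of $L^{\otimes\beta}$.
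\end{proof}

Blowing up smooth points of $M$, we can replace $M$ by any nonorientable surface. The sum of the exceptional curves defines a line bundle $\Lambda$ with $w_1(\Lambda|_M)=w_1(M)$. If there is no blow-up, put $\Lambda=\OO$. For the torus we take $S=\PP^1\times\PP^1$, $\EE_0=\OO^2$ and $\Lambda=\OO$. From now on we replace $S$ by an affine open set containing $S(\R)$.

An orientable Seifert manifold with base orbifold $M$ is the unit circle bundle of an orbifold plane bundle $\mathcal P$. This bundle has $w_1(\mathcal P)=w_1(M)$, and its isotropy at $s_l$ is a rotation of order $n_l$. Choose $\EE_0$ with the same isotropies as $\mathcal P$.

\begin{lem}\label{lem:bundle}
There is a reflexive sheaf $\EE$ on $S$ such that $\EE|_M\cong\mathcal P\oplus\R^{c+1}$ as orbifold bundles, for some $c\ge0$.
\end{lem}

\begin{proof}
The bundles $\EE_0\oplus\Lambda$ and $\mathcal P\oplus\R$ have isomorphic determinants. They are isomorphic near each $s_l$, and the trivial summand lets us choose the sign of the determinant of each local isomorphism. Hence they are isomorphic outside a disc around a smooth point $p\in M$. They differ by a clutching loop in $\pi_1(\operatorname{SO}(3))=\Z/2$. If this loop is trivial, we are done.

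Otherwise, choose a surjection from $\OO^e$ onto the ideal of $p$, with $e\ge3$. Its kernel $\mathcal K$ is locally free, and $\mathcal K\oplus\R\cong\R^e$ on $M\setminus\{p\}$. In a suitable basis near $p$ the surjection is $(s,t,0,\dots,0)$, where $s,t$ are local coordinates. So the clutching loop of $\mathcal K\oplus\R$ is given by the frame $(t,-s),(s,t),e_3,\dots$, and it is nontrivial. We can take $\EE=\EE_0\oplus\Lambda\oplus\mathcal K\oplus\OO$.
\end{proof}

\subsection{The conic bundles}

\begin{proof}[Proof of Theorem~\ref{teo:main}, (3)$\Rightarrow$(2)]
Summands $\PP^3(\R)$ and $S^1\times S^2$ can be added by blowing up \cite[Example 1.4]{KoII}, and this preserves the fibration. So it suffices to realize $N_0$.

In cases (a) and (b), let $\mathcal P$ be the plane bundle of $N_0$, and put $h=1$ on $M$.

In cases (c) and (d), let $M$ be the sphere whose cone points have the orders of the lens spaces. Let $h$ be a smooth function with $0$ as a regular value, equal to $1$ near the cone points, such that $\{h\ge0\}$ is a disc. Restrict the circle bundle of an oriented $\mathcal P$ to this disc, and collapse the circles over the boundary. The result is a connected sum of lens spaces \cite[3.7]{KoIII}. Their oriented types are determined by the isotropies and can be prescribed arbitrarily. We choose $\mathcal P$ so as to obtain $N_0$.

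Write the vectors of $\EE|_M=\mathcal P\oplus\R^{c+1}$ as $(x,t_0,\dots,t_c)$, and put
$$q=|x|^2-h\,t_0^2-t_1^2-\dots-t_c^2,\qquad\lambda_i=t_i\quad(1\le i\le c).$$
The equations $q=\lambda_1=\dots=\lambda_c=0$ cut out $N_0$ transversally in the orbifold bundle of lines of $\EE|_M$.

Near each $s_l$, we may assume that the splitting comes from an analytic linearization of the equivariant bundle. Then $q$ and the $\lambda_i$ are analytic sections of $(\operatorname{Sym}^2\EE)^\vee$ and $\EE^\vee$ near $s_l$. If $n_l$ is even, the element of order two acts by $(x,t)\mapsto(-x,t)$. So, over the other sheet, the real vectors have $x$ imaginary and $t$ real, and $q$ is negative definite there. We can therefore extend $q$ to a negative definite form over $S(\R)\setminus M$. Extend the $\lambda_i$ arbitrarily.

By a partition of unity, $q$ and the $\lambda_i$ are linear combinations of global algebraic sections with smooth coefficients. Since $S(\R)$ is compact, we can approximate the coefficients by polynomials in the $C^1$ topology. Let
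$$V\subset\operatorname{Proj}_S\bigoplus_j(\operatorname{Sym}^j\EE)^\vee$$
be the reduced zero locus of the resulting algebraic sections.

There are no real points of $V$ over $S(\R)\setminus M$. Near $s_l$, the variety $V$ is the quotient by $\Z/n_l$ of a bundle of smooth conics. The group acts on the central conic by a rotation of order $n_l$, whose fixed points are not real. The real points of the quotient fibre are the images of the real points of this conic. Hence $V$ is smooth along $V(\R)$, and $V(\R)\cong N_0$ by transversality.

The irreducible component of $V$ containing the real points has a smooth conic as generic fibre over $S$. Compactify it and resolve its singularities, without changing its smooth locus, so that the map to the projective model of $S$ is a morphism. The resulting smooth 3-fold $W$ has no further real points, because $V(\R)$ is compact and dense in $W(\R)$.
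\end{proof}

Since (2)$\Rightarrow$(1) is trivial, Theorem~\ref{teo:main} is proved.

\begin{proof}[Proof of Corollary~\ref{cor:geom}]
By \cite{GHS}, a 3-fold fibred by rational curves is rationally connected exactly when its base is geometrically rational. An orientable manifold with one of the first four geometries is Seifert fibred over an orbifold of nonnegative Euler characteristic \cite{Sc}. So it falls under (a) or (b). A manifold with one of the last two geometries is irreducible and has a unique Seifert fibration, whose base has negative Euler characteristic. It satisfies (3) exactly when this base is nonorientable and \eqref{eq:main} holds.
\end{proof}

\begin{thebibliography}{KoIII}

\bibitem[CM1]{CM1} F. Catanese, F. Mangolte, \emph{Real singular Del Pezzo surfaces and 3-folds fibred by rational curves, I}, Michigan Math. J. 56 (2008), 357--373.

\bibitem[CM2]{CM2} F. Catanese, F. Mangolte, \emph{Real singular Del Pezzo surfaces and 3-folds fibred by rational curves, II}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009), 531--557.

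\bibitem[Co]{Co} A. Comessatti, \emph{Sulla connessione delle superfizie razionali reali}, Annali di Mat. 23 (1914), 215--283.

\bibitem[Cu]{Cu} S. D. Cutkosky, \emph{Elementary contractions of Gorenstein threefolds}, Math. Ann. 280 (1988), 521--525.

\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem[HM1]{HM1} J. Huisman, F. Mangolte, \emph{Every orientable Seifert 3-manifold is a real component of a uniruled algebraic variety}, Topology 44 (2005), 63--71.

\bibitem[HM2]{HM2} J. Huisman, F. Mangolte, \emph{Every connected sum of lens spaces is a real component of a uniruled algebraic variety}, Ann. Inst. Fourier 55 (2005), 2475--2487.

\bibitem[KoI]{KoI} J. Koll\'ar, \emph{Real algebraic threefolds I. Terminal singularities}, Collect. Math. 49 (1998), 335--360.

\bibitem[KoII]{KoII} J. Koll\'ar, \emph{Real algebraic threefolds II. Minimal model program}, J. Amer. Math. Soc. 12 (1999), 33--83.

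\bibitem[KoIII]{KoIII} J. Koll\'ar, \emph{Real algebraic threefolds III. Conic bundles}, J. Math. Sci. (New York) 94 (1999), 996--1020.

\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Ma]{Ma} F. Mangolte, \emph{Topologie des vari\'et\'es alg\'ebriques r\'eelles de dimension 3}, Gaz. Math. 139 (2014), 5--34.

\bibitem[Mar]{Mar} D. Markushevich, \emph{Minimal discrepancy for a terminal cDV singularity is 1}, J. Math. Sci. Univ. Tokyo 3 (1996), 445--456.

\bibitem[Mo85]{Mo85} S. Mori, \emph{On 3-dimensional terminal singularities}, Nagoya Math. J. 98 (1985), 43--66.

\bibitem[Mo88]{Mo88} S. Mori, \emph{Flip theorem and the existence of minimal models for 3-folds}, J. Amer. Math. Soc. 1 (1988), 117--253.

\bibitem[MP1]{MP1} S. Mori, Yu. Prokhorov, \emph{On $\Q$-conic bundles}, Publ. RIMS 44 (2008), 315--369.

\bibitem[MP2]{MP2} S. Mori, Yu. Prokhorov, \emph{On $\Q$-conic bundles, II}, Publ. RIMS 44 (2008), 955--971.

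\bibitem[Na]{Na} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.

\bibitem[Re]{Re} M. Reid, \emph{Young person's guide to canonical singularities}, Proc. Sympos. Pure Math. 46, Part 1 (1987), 345--414.

\bibitem[Sc]{Sc} P. Scott, \emph{The geometries of 3-manifolds}, Bull. London Math. Soc. 15 (1983), 401--487.

\end{thebibliography}

\end{document}
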